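\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sign regular translation kernels and variation diminution]{Sign regular translation kernels and variation diminution: the theorems of Schoenberg, Edrei, and Bernstein--Widder for all sign patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convolution with an integrable function diminishes variation exactly when, up to sign, the function is a P\'olya frequency function. These functions were determined by Schoenberg (1951) on the real line and by Edrei (1953) on the integers. Without integrability, variation diminution is equivalent instead to sign regularity of the kernel $f(x-y)$, with no sign pattern prescribed.

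We classify all such kernels, on the line and on the integers. Only countably many sign patterns occur. Up to the sign of $f$, they are labelled by an index $r\in\{0,1,\ldots,\infty\}$. Index $0$ gives the functions of Schoenberg and Edrei, and index $\infty$ gives the Laplace transforms of Bernstein and Widder. Every index in between gives a further family, which we parametrize explicitly: one starts from a function of index $0$ and adds the residues at every second one of $2r$ consecutive simple poles of its Laplace transform.

The restriction on sign patterns holds in every finite order and for all periodic kernels, including bi-infinite block Toeplitz matrices. We also identify the strictly sign regular translation kernels, and thereby find all real solutions of the semi-infinite Toda lattice, with non-zero couplings of arbitrary signs, that exist for all time.
\end{abstract}

\maketitle

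\section{Introduction and main results}

Let $X$ be $\R$ or $\Z$, let $1\leq p\leq\infty$, and let $\epsilon=(\epsilon_1,\epsilon_2,\ldots)$ be a sequence of signs. A kernel $K:X\times X\to\R$ is \textit{sign regular of order $p$ with sign pattern $\epsilon$}, or SR$_p(\epsilon)$, if
\[
\epsilon_k\det\big(K(x_i,y_j)\big)_{i,j=1}^k\geq0
\]
for all integers $1\le k\leq p$ and all $x_1<\cdots<x_k$, $y_1<\cdots<y_k$ in $X$. It is \textit{strictly sign regular} (SSR$_p$) if these inequalities are strict, and \textit{totally non-negative} (TN$_p$) if they hold with every $\epsilon_k=1$. We omit $p$ when $p=\infty$, and use the same terms for finite matrices.

Sign regularity is the determinantal form of the variation diminishing (VD) property, which says that a linear map never increases the number of sign changes. For matrices this was discovered by Schoenberg \cite{S30}, Motzkin \cite{Mot36}, and Gantmacher--Krein \cite{GK50}. Choudhury--Yadav \cite{CY} recently characterized each individual sign pattern in such terms, and in \cite{CY2} they constructed SSR matrices of every size and sign pattern.

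The VD maps studied first, by Fekete--P\'olya \cite{FP12} in 1912, were convolutions. Two classical results describe sign regular convolution kernels $f(x-y)$. Bernstein \cite{Be29} and Widder \cite{Wi34} showed that the pattern $\epsilon_k=(-1)^{k(k-1)/2}$ belongs to the Laplace transforms of positive measures. Schoenberg \cite{S51} for $X=\R$, and Edrei \cite{Ed53} for $X=\Z$, settled the pattern $\epsilon_k=1$. Schoenberg \cite{S50} also proved that an \textit{integrable} VD function is TN up to sign. These theorems underlie the theory of convolution transforms \cite{HW55} and much of Karlin's book \cite{K68}; see \cite{BGKP,Ri25} for modern accounts.

Other patterns do occur. The function $e^{|x|}$ gives a single-pair kernel in the sense of \cite{GK50}, with $\epsilon_k=(-1)^{k-1}$. The kernels $(1+uv)^\alpha$ on $(0,\infty)^2$, which come from $(1+e^x)^\alpha$ by a change of variables, have patterns that vary with $\alpha$; see Jain \cite{Jain} and Khare \cite[Corollary 5.4]{Kh20}. To our knowledge, neither the possible patterns nor the kernels that have them have been determined. We do both in this article, and so describe all variation diminishing convolution kernels with no assumption on their growth.

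We first fix some terminology.

\begin{defn}
Throughout, $X$ is $\R$ or $\Z$. Integrals over $\Z$ are sums.
\begin{enumerate}
\item The \textit{rank} of a kernel is the supremum of the orders of its non-zero minors. A kernel is \textit{periodic} if $K(x+a,y+b)\equiv K(x,y)$ for some positive $a,b\in X$.
\item $S^-(\mathbf v)$ is the number of sign changes in a real vector $\mathbf v$, with zero entries ignored. A matrix $A$ is VD if $S^-(A\mathbf v)\leq S^-(\mathbf v)$ for all $\mathbf v$. A kernel is VD if all its finite submatrices are.
\item A function $f:X\to\R$ is called SR, TN, VD, of rank $\rho$, and so on, when the kernel $f(x-y)$ is.
\item We put $\epsilon_0:=1$. For $r\in\{0,1,\ldots,\infty\}$, the \textit{sign pattern of index $r$} is defined by
\[
\epsilon^{(r)}_{k+1}:=(-1)^{\min\{k,r\}}\,\epsilon^{(r)}_k\qquad(k\geq0).
\]
Thus $\epsilon^{(0)}_k=1$, $\epsilon^{(1)}_k=(-1)^{k-1}$, $\epsilon^{(2)}=(1,-1,-1,-1,\ldots)$, and $\epsilon^{(\infty)}_k=(-1)^{k(k-1)/2}$.
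\item $\cL(\R)$ consists of the Laguerre--P\'olya functions
\[
\Psi(s)=Cs^me^{-\gamma s^2+\delta s}\prod_{j}(1+\delta_js)e^{-\delta_js}
\]
other than those of the form $Ce^{\delta s}$. Here $C\neq0$, $\delta$, and the $\delta_j$ are real, $m\in\Z_{\geq0}$, $\gamma\geq0$, and $\sum\delta_j^2<\infty$.
\item $\cL(\Z)$ consists of the functions
\[
\Psi(s)=Ce^{ms}\exp(-\gamma e^s-\gamma'e^{-s})\prod_j\frac{(1-\alpha_je^s)(1-\alpha_j'e^{-s})}{(1+\beta_je^s)(1+\beta_j'e^{-s})}.
\]
Here $C\neq0$ is real, $m\in\Z$, and the other parameters are non-negative with finite sum.
\item A \textit{gap} of $\Psi\in\cL(X)$ is a connected component of $\{s\in\R:\Psi(s)\neq0\}$. It is \textit{positive} if $\Psi>0$ on it.
\end{enumerate}
\end{defn}

Replacing $K$ by $-K$, one can always arrange that $\epsilon_1=1$. This leaves $2^{p-1}$ sign patterns of order $p$. Our first result shows that a single translational symmetry rules out all but $p$ of them.

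\begin{utheorem}\label{A}
Let $1\leq p\leq\infty$, and let $K$ be a periodic SR$_p(\epsilon)$ kernel of rank at least $p$, with $\epsilon_1=1$.
\begin{itemize}
\item[(1)] There is $r\in\{0,1,\ldots,\infty\}$ such that $\epsilon_k=\epsilon^{(r)}_k$ for all $k\leq p$.
\item[(2)] If $r$ is finite and $r+2\leq p$, then $K$ has infinite rank. Moreover, it is the sum of a periodic TN$_{p-r}$ kernel and a non-negative kernel of rank at most $r$.
\end{itemize}
\end{utheorem}

\begin{rem}
No such restriction holds for finite Toeplitz matrices. Given signs $\theta_1,\ldots,\theta_n$, put $f(x)=\sum_{l=1}^n\theta_l\delta^ll^x$. By the Cauchy--Binet formula, for small $\delta>0$ the matrix $(f(i-j))_{i,j=1}^n$ is SSR with $\epsilon_k=(-1)^{k(k-1)/2}\theta_1\cdots\theta_k$.
\end{rem}

Our main theorem finds all translation kernels of each index. To state it we recall the case $r=0$, in a form that is invariant under multiplication by exponentials.

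\begin{theorem}[Schoenberg \cite{S51}, Edrei \cite{Ed53}; see also {\cite[Chapters 7, 8]{K68}}]\label{SE}
For every $\Psi\in\cL(X)$ and every positive gap $I$ of $\Psi$, there is a TN function $\Lambda$ on $X$ such that
\begin{equation}\label{Laplace}
\int_X\Lambda(x)e^{-sx}\,dx=\frac1{\Psi(s)}\qquad(\re s\in I),
\end{equation}
with absolute convergence. Conversely, every measurable TN function that has rank at least $2$ and is not almost everywhere zero satisfies \eqref{Laplace} for some such $\Psi$ and $I$.
\end{theorem}

\begin{utheorem}\label{B}
Let $f:X\to\R$ be measurable and not almost everywhere zero. The following statements are equivalent.
\begin{itemize}
\item[(1)] $f$ is variation diminishing.
\item[(2)] $f$ is sign regular.
\item[(3)] One of $f$ and $-f$ has one of the following two forms.
\begin{itemize}
\item[(a)] $\int_\R e^{sx}\,d\nu(s)$, where $\nu$ is a positive measure for which the integral is finite for all $x\in X$.
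\item[(b)] For an integer $r\geq0$,
\begin{equation}\label{main}
F_{\Psi,I,r}(x):=\Lambda(x)+\sum_{j=1}^r\frac{e^{s_{2j}x}}{\Psi'(s_{2j})}.
\end{equation}
Here $\Psi,I,\Lambda$ are as in Theorem \ref{SE}, with $\Lambda$ continuous if $r\geq1$. The function $\Psi$ is required to have at least $2r$ real zeros to the right of $I$, and the first $2r$ of them, $s_1<\cdots<s_{2r}$, are required to be simple.
\end{itemize}
\end{itemize}
The functions in (a) are SR$(\epsilon^{(\infty)})$. The function $F_{\Psi,I,r}$ has infinite rank, is SR$(\epsilon^{(r)})$, and determines $\Psi$, $I$, and $r$.
\end{utheorem}

Changing variables, one obtains the classification of sign regular kernels $f(x+y)$ on $X\times X$, and of sign regular kernels $F(uv)$ and $F(u/v)$ on $(0,\infty)^2$.

\begin{rem}
For $r\geq1$, the simplest functions of index $r$ come from $\Psi(s)=\prod_{j=1}^{2r}(s-s_j)$ and $I=(-\infty,s_1)$. They are
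\[
\sum_{j\text{ even}}\frac{e^{s_jx}}{|\Psi'(s_j)|}\quad\text{for }x\geq0,\qquad\qquad
\sum_{j\text{ odd}}\frac{e^{s_jx}}{|\Psi'(s_j)|}\quad\text{for }x\leq0.
\]
For $r=1$ this includes $\frac12e^{|x|}$. Taking $s_j=j-1$ shows that
\[
(u+v)^{2r-1}+|u-v|^{2r-1}
\]
is SR$(\epsilon^{(r)})$ on $(0,\infty)^2$. The function $(1+e^x)^\alpha$, with $r-1<\alpha<r$, corresponds to $\Psi(s)=\Gamma(-\alpha)/(\Gamma(-s)\Gamma(s-\alpha))$ and $I=(\alpha-r,0)$.
\end{rem}

Our last theorem decides which of these kernels are strictly sign regular. For index $0$ on $\R$, this was done by Schoenberg--Whitney \cite{SW53}. Given a smooth function $f$, put $\tau_0:=1$ and $\tau_k:=\det(f^{(i+j)})_{i,j=0}^{k-1}$.

\begin{utheorem}\label{C}
Let $f:X\to\R$ be continuous. The following statements are equivalent.
\begin{itemize}
\item[(1)] $f$ is SSR.
\item[(2)] $f$ is as in Theorem \ref{B}(3), and on no half-line does it satisfy a non-trivial homogeneous linear differential equation (for $X=\Z$, difference equation) with constant coefficients.
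\end{itemize}
When $X=\R$, they are also equivalent to:
\begin{itemize}
\item[(3)] $f$ is smooth and no $\tau_k$ has a real zero.
\end{itemize}
Every $\epsilon^{(r)}$, $0\leq r\leq\infty$, is the sign pattern of such a function.
\end{utheorem}

This has a consequence for the semi-infinite Toda lattice
\begin{equation}\label{Toda}
a_k'=a_k(b_{k+1}-b_k),\qquad b_k'=a_k-a_{k-1}\qquad(k\geq1,\ a_0:=0).
\end{equation}
Berezanskii \cite{Ber86} integrated this system for bounded data with positive couplings $a_k$. For the finite lattice with couplings of both signs, blow-up was studied by Kodama--Ye \cite{KY96} and Gekhtman--Shapiro \cite{GS97}. The following result needs no assumption on the signs or the growth of the data.

\begin{cor}\label{D}
The real solutions of \eqref{Toda} that are defined on all of $\R$ and have $a_k(0)\neq0$ for all $k\geq1$ are precisely
\begin{equation}\label{Todasol}
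a_k=\frac{\tau_{k+1}\tau_{k-1}}{\tau_k^2},\qquad b_k=\frac{\tau_k'}{\tau_k}-\frac{\tau_{k-1}'}{\tau_{k-1}},
\end{equation}
where $f:\R\to(0,\infty)$ is as in Theorem \ref{C}. If $f$ has index $r$, then $a_k>0$ for $1\le k\leq r$ and $a_k<0$ for $k>r$. In particular, no such solution has $a_k<0<a_{k+1}$.
\end{cor}

We briefly describe the proofs. A corner Schur complement of an SR matrix is again SR (see \cite{Ando87}). We let the corner tend to infinity, which subtracts from $f$ its leading exponential and shifts its sign pattern. This step is akin to the removal of poles by Aissen--Schoenberg--Whitney \cite{ASW52}. Carrying it out at both ends of the line and comparing the results leads to \eqref{main}. For the converse, the classical argument with Rolle's theorem \cite{HW55} leaves room for one extra sign change. We exclude it by applying Rolle's theorem in two ways, for which the sign rule of \cite{CY} gives opposite conclusions.

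\section{The Proofs}

Theorem \ref{A} rests on two lemmas, one for each value of $\epsilon_2$.

\begin{lemma}\label{concave}
A periodic TN$_2$ kernel $K$ of rank at least $2$ has a positive minor of every order.
\end{lemma}

\begin{proof}
Choose $x_1<x_2$ and $y_1<y_2$ that give a positive $2\times2$ minor. Replacing the period $(a,b)$ by a multiple, we may assume that $x_3:=x_1+a>x_2$ and $y_3:=y_1+b>y_2$. The matrix $M=(K(x_i,y_j))_{i,j=1}^3$ is TN$_2$ and has positive diagonal. Hence
\[
M_{13}M_{31}M_{22}^2\leq(M_{12}M_{23})(M_{21}M_{32})\leq M_{12}M_{21}M_{22}M_{33}<M_{11}M_{22}^2M_{33}.
\]
Put $t_n:=K(x_1+na,y_1)/M_{11}$, so that $K(x_1+ia,y_1+jb)=M_{11}t_{i-j}$. Then $t_0=1$, and we have just shown that $t_1t_{-1}<1$. The TN$_2$ property gives $t_{\pm(n+1)}\leq t_{\pm n}t_{\pm1}$, so $0\leq t_{\pm n}\leq t_{\pm1}^n$ for $n\geq1$.

In the expansion of $\det(t_{(i-j)L})_{i,j=1}^k$, the identity permutation contributes $1$. Every other permutation contributes at most $(t_1t_{-1})^L$ in absolute value. So this determinant is positive for large $L$.
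\end{proof}

\begin{lemma}\label{peel}
Let $K\neq0$ be a periodic SR$_p(\epsilon)$ kernel, where $p\geq2$, $\epsilon_1=1$, and $\epsilon_2=-1$.
\begin{itemize}
\item[(1)] There is a non-negative kernel $R$ of rank at most $1$, with the same period, such that $K-R$ is SR$_{p-1}(\epsilon')$, where $\epsilon'_k:=(-1)^k\epsilon_{k+1}$.
\item[(2)] Suppose $K(x,y)=f(x-y)$ with $f$ measurable. Then $f$ is positive, continuous, and log-convex. Let $\lambda:=\lim_{x\to+\infty}x^{-1}\log f(x)\in(-\infty,\infty]$. If $\lambda=\infty$, one can take $R=0$. Otherwise one can take
\[
R(x,y)=ce^{\lambda(x-y)},\qquad c:=\lim_{x\to+\infty}e^{-\lambda x}f(x)\in[0,\infty).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(1) Choose $\xi_0,\zeta_0$ with $K(\xi_0,\zeta_0)>0$, and put $\xi_m:=\xi_0+ma$ and $\zeta_n:=\zeta_0-nb$. Then $K(\xi_m,\zeta_n)=t_{m+n}$ depends only on $m+n$. It is positive, because $\epsilon_2=-1$ gives $t_0^2\leq t_nt_{-n}$. Define
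\[
R_{m,n}(x,y):=\frac{K(x,\zeta_n)K(\xi_m,y)}{K(\xi_m,\zeta_n)}.
\]
Once $\xi_m>x$ and $\zeta_n<y$, this is non-increasing in both $m$ and $n$, again because $\epsilon_2=-1$. So it has a limit $R(x,y)\geq0$ as $m,n\to\infty$, and $R$ has rank at most $1$. The identity $R_{m,n}(x+a,y+b)=R_{m-1,n+1}(x,y)$ shows that $R$ is periodic.

Now fix increasing tuples $(x_i)_{i=1}^k$ and $(y_j)_{j=1}^k$ with $k+1\leq p$, and let $m,n$ be large. By the Schur complement formula, the minor of $K$ with rows $x_1,\ldots,x_k,\xi_m$ and columns $\zeta_n,y_1,\ldots,y_k$ equals
\[
(-1)^kK(\xi_m,\zeta_n)\det\big((K-R_{m,n})(x_i,y_j)\big)_{i,j=1}^k.
\]
Thus $\epsilon'_k$ times the last determinant is non-negative. Letting $m,n\to\infty$ proves (1).

(2) Here $f(x)^2\leq f(x-h)f(x+h)$ for all $x,h\in X$. Since $f\not\equiv0$, it follows that $f>0$ everywhere. The function $\log f$ is measurable and midpoint convex, hence convex and continuous.

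Take $a=b=1$ and $\xi_0=\zeta_0=0$, so that $R_{m,n}(x,y)=f(x+n)f(m-y)/f(m+n)$. By monotonicity we may let $m\to\infty$ first, with $y+n>0$. If $\lambda=\infty$, the limit is $0$. Otherwise it is $f(x+n)e^{-\lambda(y+n)}$. In that case $e^{-\lambda x}f(x)$ is non-increasing, and letting $n\to\infty$ gives $ce^{\lambda(x-y)}$.
\end{proof}

Write $\eta_k:=\epsilon_{k-1}\epsilon_k$. Passing from $\epsilon$ to $\epsilon'$ replaces $(\eta_1,\eta_2,\ldots)$ by $(-\eta_2,-\eta_3,\ldots)$. The pattern $\epsilon^{(r)}$ has $\eta_k=(-1)^{\min\{k-1,r\}}$. So in the setting of Lemma \ref{peel}, and up to the orders involved,
\begin{equation}\label{shift}
\epsilon=\epsilon^{(r)}\quad\Longleftrightarrow\quad\epsilon'=\epsilon^{(r-1)}\qquad(r\geq1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Put $K_0:=K$. Suppose $K_j$ has been defined, and is periodic and SR$_{p-j}$, with first sign $1$ and rank at least $p-j$. If $p-j\geq2$ and its second sign is $-1$, apply Lemma \ref{peel} to it and put $K_{j+1}:=K_j-R$. This kernel has the same properties with $j+1$ in place of $j$. Note that the second sign of $K_j$ is $(-1)^j\eta_{j+2}$.

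If a second sign equal to $1$ is never met, then $\eta_k=(-1)^{k-1}$ for all $k\leq p$. So $\epsilon$ agrees with $\epsilon^{(\infty)}$ up to order $p$, and it does not agree with any $\epsilon^{(r)}$ as in (2).

Otherwise, the process stops at a finite step $r$ with $r+2\leq p$, and $K_r$ is TN$_2$ of rank at least $2$. By Lemma \ref{concave}, $K_r$ has infinite rank and is TN$_{p-r}$. By \eqref{shift}, $\epsilon$ agrees with $\epsilon^{(r)}$ up to order $p$, and this determines $r$. Finally, $K-K_r$ is a sum of $r$ non-negative kernels of rank at most $1$. This proves both parts.
\end{proof}

\subsection{The Classification of Translation Kernels}

The proof of Theorem \ref{B} uses two facts about finite matrices. In the second, the inequality is due to Schoenberg \cite{S30}, and we take the sign rule from \cite{CY}.

\begin{theorem}[Motzkin \cite{Mot36}; see also {\cite[Chapter V]{GK50}}]\label{Motzkin}
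Let $A$ be a VD matrix of rank $\rho$. No two minors of $A$ of the same order $k<\rho$ have opposite signs. Neither do two minors of order $\rho$ that use the same columns.
\end{theorem}

\begin{theorem}[Choudhury--Yadav {\cite[Theorem C]{CY}}]\label{signrule}
An SR$(\epsilon)$ matrix $A$ is VD. If $A\mathbf v\neq\mathbf 0$ and $S^-(A\mathbf v)=S^-(\mathbf v)=m$, then the product of the first non-zero entries of $A\mathbf v$ and $\mathbf v$ has sign $\epsilon_m\epsilon_{m+1}$.
\end{theorem}

The following notation lets us treat $\R$ and $\Z$ together. For $\lambda\in\R$, put
\[
\begin{array}{lll}
\omega(s):=s, & \partial_\lambda u(x):=u'(x)-\lambda u(x) & \text{if }X=\R,\\[2pt]
\omega(s):=1-e^{-s},\quad & \partial_\lambda u(x):=u(x)-e^\lambda u(x-1)\quad & \text{if }X=\Z.
\end{array}
\]
In both cases $\omega'(0)=1$, and $\omega(s)$ has the sign of $s$ for real $s$. We have $\partial_\lambda e^{sx}=\omega(s-\lambda)e^{sx}$, and $\partial_\lambda$ multiplies Laplace transforms by $\omega(s-\lambda)$. Also, $e^{-\lambda x}\partial_\lambda u$ is the derivative, or the backward difference, of $e^{-\lambda x}u$.

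\begin{proof}[Proof of Theorem \ref{B}]
We show that $(1)\Longleftrightarrow(2)$, then that $(2)\implies(3)$, and finally that $(3)\implies(2)$ along with the remaining assertions.

\smallskip
\noindent$(1)\Longleftrightarrow(2)$. Theorem \ref{signrule} gives $(2)\implies(1)$. Theorem \ref{Motzkin} gives the converse if $f$ has infinite rank, since any two minors lie in a finite submatrix of larger rank. If $f$ is VD of finite rank $\rho$, it remains to consider the minors of order $\rho$.

Let $e_1,\ldots,e_\rho$ be a basis of the span of the translates of $f$. The function $f(x+t)$ lies in this span in each variable separately. So $f(x-y)=\sum_{i,j}C_{ij}e_i(x)e_j(-y)$ for a matrix $C$, and
\[
\det\big(f(x_i-y_j)\big)_{i,j=1}^\rho=\det C\cdot\det\big(e_i(x_j)\big)\cdot\det\big(e_i(-y_j)\big).
\]
By Theorem \ref{Motzkin}, $\det(e_i(x_j))$ does not change sign on increasing tuples. The same is then true of the last factor, so $f$ is SR.

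\smallskip
\noindent$(2)\implies(3)$. We may assume that $f\geq0$. If $f$ has finite rank $\rho$, then Theorem \ref{A} with $p=\rho$ shows that $f$ is SR$(\epsilon^{(\infty)})$. If the rank is infinite, we use $p=\infty$. Hence there are two cases.

\smallskip
\noindent\textbf{Case I.} $f$ is SR$(\epsilon^{(\infty)})$.

Then $f$ is continuous by Lemma \ref{peel}, and the kernel $f(x+y)$ is TN. In particular, this kernel is positive semidefinite. For $X=\R$, the Bernstein--Widder theorem \cite{Be29,Wi34} states that continuous functions with this last property have the form (a).

Let $X=\Z$. For each $N\geq1$, the Hankel matrices $(f(i+j-N))_{i,j\geq0}$ and $(f(i+j+1-N))_{i,j\geq0}$ are positive semidefinite. By Stieltjes' theorem, $(f(n-N))_{n\geq0}$ is the moment sequence of a measure on $[0,\infty)$. Multiplying it by $t^N$ gives a measure $\nu_N$ on $(0,\infty)$ with $\int t^n\,d\nu_N=f(n)$ for all $n>-N$. The moments of orders $n\pm1$ show that, for fixed $n$ and large $N$, the measures $t^n\,d\nu_N$ are tight on $(0,\infty)$. So a weak limit point of the $\nu_N$ has moments $f(n)$ for all $n\in\Z$. Putting $t=e^s$ gives (a).

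\smallskip
\noindent\textbf{Case II.} $f$ has infinite rank and is SR$(\epsilon^{(r)})$ with $r$ finite.

For $r=0$ we are done by Theorem \ref{SE}, so let $r\geq1$. Starting from $f_0:=f$, Lemma \ref{peel} and \eqref{shift} produce continuous functions $f_1,\ldots,f_r$ of infinite rank, where $f_j$ is SR$(\epsilon^{(r-j)})$. A function of infinite rank has only one sign pattern, so $f_j\neq f_{j-1}$. Hence
\[
f_j(x)=f_{j-1}(x)-c_je^{\lambda_jx},\qquad c_j>0,\qquad f_{j-1}(x)\sim c_je^{\lambda_jx}\quad(x\to+\infty).
\]
Since $f_j(x)=o(e^{\lambda_jx})$ at $+\infty$, we have $\lambda_1>\cdots>\lambda_r$.

The kernel of $f(-x)$ is the transpose of that of $f$, so we can argue in the same way at $-\infty$. Writing $g:=f_r$, we obtain
\begin{equation}\label{two}
f(x)=g(x)+\sum_{j=1}^rc_je^{\lambda_jx}=h(x)+\sum_{j=1}^rd_je^{\mu_jx}.
\end{equation}
Here $g$ and $h$ are continuous TN functions of infinite rank, all $d_j>0$, $\mu_1<\cdots<\mu_r$, and $f(x)\sim d_1e^{\mu_1x}$ at $-\infty$.

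Suppose that $1\leq j\leq r$ and $f_{j-1}(x)\sim d_1e^{\mu_1x}$ at $-\infty$. The function $\log f_{j-1}$ is convex and not affine, and its limiting slopes are $\mu_1$ and $\lambda_j$. Therefore $\mu_1<\lambda_j$, and so $f_j$ has the same asymptotics at $-\infty$. By induction and symmetry,
\begin{equation}\label{ends}
\begin{aligned}
\mu_1&<\lambda_r, &\qquad g(x)&\sim d_1e^{\mu_1x}\quad(x\to-\infty),\\
\mu_r&<\lambda_1, & h(x)&\sim c_1e^{\lambda_1x}\quad(x\to+\infty).
\end{aligned}
\end{equation}

By Theorem \ref{SE}, the Laplace transform of $g$ equals $1/\Psi$ on a positive gap $I$ of some $\Psi\in\cL(X)$. A finite endpoint of $I$ is a pole of $1/\Psi$, so the integral cannot converge beyond it. Hence \eqref{ends} gives $I=(\alpha,\mu_1)$ for some $\alpha\geq-\infty$. Likewise, the transform of $h$ converges on an interval $(\lambda_1,\beta)$.

For a function $u$, let $u^+(s)$ and $u^-(s)$ denote the integrals of $u(x)e^{-sx}$ over $x\geq0$ and $x<0$ respectively. Then $g^+$ is holomorphic for $\re s>\alpha$, and $h^-$ is holomorphic for $\re s<\beta$. The relation $g^++g^-=1/\Psi$ continues $g^+$ and $g^-$ meromorphically to the plane. For $u(x)=e^{\lambda x}$, the continuations are $u^\pm(s)=\pm1/\omega(s-\lambda)$, and their sum is zero.

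The first expression in \eqref{two} now shows that $f^+$ and $f^-$ continue meromorphically, with $f^++f^-=1/\Psi$. We compute $f^+$ from the first expression and $f^-$ from the second. This gives, for $\alpha<\re s<\beta$,
\begin{equation}\label{poles}
\frac1{\Psi(s)}=g^+(s)+h^-(s)+\sum_{j=1}^r\frac{c_j}{\omega(s-\lambda_j)}-\sum_{j=1}^r\frac{d_j}{\omega(s-\mu_j)}.
\end{equation}

The first two terms are holomorphic near $[\mu_1,\lambda_1]$. So the zeros of $\Psi$ in this interval are simple. The residue $1/\Psi'$ at such a zero can be positive only at some $\lambda_j$, and negative only at some $\mu_j$. By \eqref{ends}, the residues at $\mu_1$ and $\lambda_1$ are $-d_1$ and $c_1$. Since $\Psi'$ alternates in sign at consecutive simple zeros, the number of zeros in $[\mu_1,\lambda_1]$ is $2q$ for some $1\leq q\leq r$.

We claim that $q=r$, and prove this by induction on $r$. It is clear for $r=1$. For $r>1$, the function $f_1$ has index $r-1$ and leads to the same $g$ and $\Psi$. Its exponents at $-\infty$ and $+\infty$ are $\mu_1$ and $\lambda_2$. By induction, $[\mu_1,\lambda_2]$ contains $2r-2$ zeros of $\Psi$. As $\lambda_1$ is a further zero, $q=r$.

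Denote the zeros by $\mu_1=s_1<\cdots<s_{2r}=\lambda_1$. The $r$ zeros $s_2,s_4,\ldots,s_{2r}$ have positive residues, so they are exactly the $\lambda_j$. Similarly, the other $r$ zeros are exactly the $\mu_j$. In particular no $\lambda_i$ equals a $\mu_j$, and \eqref{poles} gives $c_j=1/\Psi'(\lambda_j)$. By \eqref{two}, $f=F_{\Psi,I,r}$ with $\Lambda=g$.

\smallskip
\noindent$(3)\implies(2)$. For $f$ as in (a), the Cauchy--Binet formula gives
\[
\det\big(f(x_i-y_j)\big)=\int_{t_1<\cdots<t_k}\det(e^{t_lx_i})\det(e^{-t_ly_j})\,d\nu(t_1)\cdots d\nu(t_k).
\]
The integrand has sign $(-1)^{k(k-1)/2}$, so $f$ is SR$(\epsilon^{(\infty)})$.

Now let $f=F_{\Psi,I,r}$. The function $\Lambda$ is not an exponential, because its Laplace transform converges. So it has rank at least $2$, and hence infinite rank by Lemma \ref{concave}. Thus $f$ also has infinite rank. We prove that $f$ is SR$(\epsilon^{(r)})$ by induction on $r$, for all $\Psi$ and $I$ at once. There is nothing to prove for $r=0$, so let $r\geq1$.

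For each gap $J$ of $\Psi$, apply Theorem \ref{SE} to $\Psi$ or $-\Psi$ to get a function $\Lambda_J$ with transform $1/\Psi$ on $J$. We use its continuous version
\[
\Lambda_J(x)=\frac1{2\pi}\int\frac{e^{(\sigma+it)x}}{\Psi(\sigma+it)}\,dt\qquad(\sigma\in J).
\]
The integral is over $[-\pi,\pi]$ if $X=\Z$, and over $\R$ if $X=\R$. In the latter case $\Psi$ has at least two zeros, so $1/\Psi(\sigma+it)=O(t^{-2})$ as $|t|\to\infty$, locally uniformly in $\sigma$. In both cases $\Lambda_J(x)=O(e^{\sigma x})$ on $X$ for every $\sigma\in J$.

Let $J_1$ and $J_2$ be the gaps immediately to the right of $s_1$ and $s_2$. The residue theorem gives
\begin{equation}\label{residue}
\Lambda=\Lambda_{J_1}-\frac{e^{s_1x}}{\Psi'(s_1)}=\Lambda_{J_2}-\frac{e^{s_1x}}{\Psi'(s_1)}-\frac{e^{s_2x}}{\Psi'(s_2)}.
\end{equation}
Since $I$ is positive, $\Psi'(s_j)$ has sign $(-1)^j$, and $J_2$ is positive. Hence $f>0$, and
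\begin{equation}\label{asymp}
f(x)\sim\frac{e^{s_{2r}x}}{\Psi'(s_{2r})}\quad(x\to+\infty),\qquad
f(x)\sim\frac{e^{s_1x}}{|\Psi'(s_1)|}\quad(x\to-\infty).
\end{equation}

Next we lower the index in two ways. The functions
\[
\Psi_1(s):=\frac{\Psi(s)}{\omega(s-s_1)},\qquad\Psi_2(s):=-\frac{\Psi(s)}{\omega(s-s_{2r})}
\]
belong to $\cL(X)$. Moreover, $J_2$ is a positive gap of $\Psi_1$, and $I$ is a positive gap of $\Psi_2$. Substitute the last expression of \eqref{residue} into \eqref{main} and apply $\partial_{s_1}$. Separately, apply $\partial_{s_{2r}}$ to \eqref{main} itself. Comparing Laplace transforms for the terms $\partial_{s_1}\Lambda_{J_2}$ and $\partial_{s_{2r}}\Lambda$, we find
\begin{equation}\label{lower}
\partial_{s_1}f=F_{\Psi_1,J_2,r-1},\qquad\partial_{s_{2r}}f=-F_{\Psi_2,I,r-1}.
\end{equation}
On $\R$ these identities hold at first for distributions. Their right sides are locally integrable, so $f$ is locally absolutely continuous and they hold almost everywhere. We use the right sides as the values of the left sides at every point. By the induction hypothesis, $F_{\Psi_1,J_2,r-1}$ and $F_{\Psi_2,I,r-1}$ are both SR with the \textit{same} pattern $\epsilon^{(r-1)}$.

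We now show that $f$ is VD. Let $u(x)=\sum_{j=1}^nv_jf(x-y_j)$, where $y_1<\cdots<y_n$ and $S^-(\mathbf v)=m$. We may assume that the first non-zero entry of $\mathbf v$ is positive. Suppose for contradiction that there are points $x_0<\cdots<x_{m+1}$ and a sign $\theta$ with $\theta(-1)^iu(x_i)>0$ for all $i$. For $\lambda\in\{s_1,s_{2r}\}$, the increments of $e^{-\lambda x}u(x)$ between these points alternate in sign. So there are points $z_i\in(x_i,x_{i+1}]$, depending on $\lambda$, such that
\[
-\theta(-1)^i\,\partial_\lambda u(z_i)>0\qquad(0\leq i\leq m).
\]
Thus the matrix $(\partial_\lambda f(z_i-y_j))$ sends $\mathbf v$ to a vector with $m$ sign changes and first sign $-\theta$. By \eqref{lower} and Theorem \ref{signrule}, the two choices of $\lambda$ give
\[
-\theta=\epsilon^{(r-1)}_m\epsilon^{(r-1)}_{m+1}\qquad\text{and}\qquad\theta=\epsilon^{(r-1)}_m\epsilon^{(r-1)}_{m+1}.
\]
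This is a contradiction. So $f$ is VD, and hence SR$(\epsilon)$ for some $\epsilon$ with $\epsilon_1=1$.

It remains to identify $\epsilon$. By \eqref{asymp}, $f(x)f(-x)>f(0)^2$ for large $x$, so $\epsilon_2=-1$. By Lemma \ref{peel} and \eqref{asymp}, the function
\[
f(x)-\frac{e^{s_{2r}x}}{\Psi'(s_{2r})}=F_{\Psi,I,r-1}(x)
\]
is SR$(\epsilon')$. It has infinite rank, and it is SR$(\epsilon^{(r-1)})$ by the induction hypothesis. Hence $\epsilon'=\epsilon^{(r-1)}$, and \eqref{shift} gives $\epsilon=\epsilon^{(r)}$. This finishes the induction.

Finally, $f$ determines its sign pattern, and hence $r$. Subtracting the leading exponential at $+\infty$ a total of $r$ times recovers $\Lambda$, which determines $\Psi$ and $I$.
\end{proof}

\subsection{Strict Sign Regularity and the Toda Lattice}

For Theorem \ref{C} we need three more classical results.

\begin{theorem}\label{classical}
\begin{itemize}
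\item[(1)] \textup{(Gantmacher--Krein \cite{GK50})} Every SR$(\epsilon)$ matrix is a limit of SSR$(\epsilon)$ matrices.
\item[(2)] \textup{(Fekete \cite{FP12}, Karlin \cite{K68})} A matrix is SSR$(\epsilon)$ if, for each $k$, all its $k\times k$ minors with consecutive rows and consecutive columns are non-zero with sign $\epsilon_k$.
\item[(3)] \textup{(P\'olya \cite{Po22})} Let $u_1,\ldots,u_k$ be smooth functions on $\R$. If the Wronskian of $u_1,\ldots,u_j$ has no zero for each $j\leq k$, then $\det(u_i(x_j))\neq0$ for all distinct $x_1,\ldots,x_k$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{compound}
\begin{itemize}
\item[(1)] If $f:\Z\to\R$ is SR$(\epsilon)$, then $D_k(n):=\det(f(n+i-j))_{i,j=1}^k$ is an SR$_2$ function with signs $(\epsilon_k,\epsilon_{k-1}\epsilon_{k+1})$.
\item[(2)] An SR$_2$ function on $X$ that has a zero vanishes on a half-line.
\end{itemize}
\end{lemma}

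\begin{proof}
(1) Let $A$ be an SSR$(\epsilon)$ matrix, and let $B$ be the matrix of its $k\times k$ minors with consecutive rows and columns. The entries of $B$ have sign $\epsilon_k$. By the Desnanot--Jacobi identity, its $2\times2$ minors with consecutive rows and columns have sign $\epsilon_{k-1}\epsilon_{k+1}$. Multiplying the corresponding inequalities shows that all its $2\times2$ minors have this sign. By Theorem \ref{classical}(1), the weak inequalities persist when $A$ is SR$(\epsilon)$. Apply this to the finite sections of $(f(i-j))$.

(2) We may assume that the function $u$ is non-negative, with $u(x_0)=0$. If its second sign is $-1$, then $u(x)^2\leq u(x_0)u(2x-x_0)=0$ for all $x$. If it is $1$, then $u(y)u(z)\leq u(x_0)u(y+z-x_0)=0$ whenever $y<x_0<z$. So $u$ vanishes on one side of $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose (1) holds. Then $f$ is as in Theorem \ref{B}(3). If $f$ satisfied an equation of order $d$ on a half-line, then any $d+1$ translates of $f$ would be linearly dependent on a smaller half-line, and some minor would vanish. So $(1)\implies(2)$.

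Assume (2) with $X=\Z$. Suppose that $k$ is the least integer for which $D_k$ has a zero. By Lemma \ref{compound}, $D_k$ vanishes on a half-line. Now $D_k$ is the Casorati determinant of $k$ consecutive translates of $f$, and that of $k-1$ consecutive translates has no zero. So the $k$ translates are linearly dependent on a half-line, contrary to (2). Hence no $D_k$ has a zero, and Theorem \ref{classical}(2) gives (1).

Assume (2) with $X=\R$. We first check that $f$ is smooth. This is clear in case (a) of Theorem \ref{B}. In case (b), $\Psi$ is not a polynomial times $e^{\delta s}$, since otherwise $f$ would be an exponential polynomial on a half-line. So $\Psi$ has a Gaussian factor or infinitely many zeros. Then $1/\Psi$ decays faster than every power on vertical lines, and $f$ is smooth.

As $h\to0^+$, we have
\[
h^{-k(k-1)}\det\big(f(x+(i-j)h)\big)_{i,j=1}^k\longrightarrow(-1)^{k(k-1)/2}\tau_k(x)
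\]
locally uniformly in $x$. Applying Lemma \ref{compound}(1) to the sequences $(f(nh))_{n\in\Z}$ and passing to the limit, we see that $\tau_k$ is SR$_2$. If $k$ is the least integer for which $\tau_k$ has a zero, then $\tau_k$ vanishes on a half-line. It is the Wronskian of $f,f',\ldots,f^{(k-1)}$, and $\tau_{k-1}$ has no zero. So these functions are linearly dependent on that half-line, contrary to (2). This proves (3).

Assume (3). By Theorem \ref{classical}(3), $\det(f^{(l-1)}(x_i-y))_{i,l=1}^j\neq0$ for all $j$, all $y$, and all distinct $x_i$. Up to sign, these are the Wronskians of the functions $y\mapsto f(x_i-y)$. A second application of the same result shows that no minor of $f(x-y)$ vanishes. The set of pairs of increasing $k$-tuples is connected, so all minors of order $k$ have the same sign. This proves (1).

For the last assertion, let $r$ be finite and take $\Psi(s)=e^{-s^2}\prod_{j=1}^{2r}(s-j)$, with $I$ its leftmost gap. Then $F_{\Psi,I,r}$ is real-analytic and of infinite rank, so it satisfies (2). For $r=\infty$, take $e^{x^2}$. The restrictions of these functions to $\Z$ are SSR with the same patterns.
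\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
For every smooth $f$, the Desnanot--Jacobi identity gives
\begin{equation}\label{bilinear}
\tau_{k+1}\tau_{k-1}=\tau_k\tau_k''-(\tau_k')^2.
\end{equation}
If no $\tau_k$ has a zero, this says that the function $a_k$ in \eqref{Todasol} equals $(\log|\tau_k|)''$. It follows that \eqref{Todasol} solves \eqref{Toda}.

Conversely, consider a solution on $\R$ with all $a_k(0)\neq0$. It is smooth, and by the first equation in \eqref{Toda} no $a_k$ with $k\geq1$ has a zero. Define
\[
T_0:=1,\qquad T_1(x)=f(x):=\exp\int_0^xb_1,\qquad T_{k+1}:=\frac{a_kT_k^2}{T_{k-1}}.
\]
By induction, \eqref{Toda} gives $(\log|T_k/T_{k-1}|)'=b_k$, and hence $(\log|T_k|)''=a_k$. So the $T_k$ satisfy the recursion \eqref{bilinear}, and $T_k=\tau_k$ for all $k$. Thus $f$ satisfies condition (3) of Theorem \ref{C}, and the solution is given by \eqref{Todasol}.

Finally, if $f$ has index $r$, then $\tau_k$ has sign $(-1)^{k(k-1)/2}\epsilon^{(r)}_k$. So $a_k$ has sign
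\[
-\epsilon^{(r)}_{k-1}\epsilon^{(r)}_{k+1}=-(-1)^{\min\{k-1,r\}+\min\{k,r\}},
\]
which is $1$ for $k\leq r$ and $-1$ for $k>r$.
\end{proof}

\end{document}
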